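\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Coh}{Coh}

\title[Homological mirror symmetry for $G/P$]{Homological mirror symmetry for $G/P$ and the Borel--Weil theorem in Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every complex semisimple group $G$ and parabolic subgroup $P$, we prove that the derived category of coherent sheaves on $G/P$ is equivalent to the derived Fukaya--Seidel category of Rietsch's mirror. Powers of the canonical bundle correspond to twists of the totally positive locus. As an application, the irreducible representations of $\g$ are realized on spans of Lagrangian intersection points, with $\g$ acting through symplectic cohomology. This extends a theorem of Lekili and Pascaleff for $\mathfrak{sl}_2$.
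\end{abstract}

\maketitle

\section{Introduction}

This paper is about the mirror of a projective homogeneous space $Y=G/P$, and about how representations of $\g=\operatorname{Lie}G$ appear in its Floer theory. Rietsch \cite{R} attached to $Y$ a Landau--Ginzburg model $W:\cR\to\C$, where $\cR$ is an open Richardson variety for the Langlands dual group. One direction of Kontsevich's conjecture, in the form stated in \cite{LP}, is
\begin{equation}\label{HMS}
D^b\Coh(G/P)\simeq D^\pi\mathcal F(\cR,W).
\end{equation}
Forgetting $W$ should correspond to restricting sheaves to the complement $\cR^\vee$ of an anticanonical divisor $D\subset Y$.

Guided by \eqref{HMS}, Lekili and Pascaleff \cite{LP} predicted that $\g$ embeds in $SH^1(\cR)$, and showed how such an embedding acts on Floer cohomology. For $\g=\mathfrak{sl}_2$ they proved a mirror Borel--Weil theorem: the intersection points of $\mathbb R_+\subset\C^*$ with its twists span the irreducible representations.

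The version of \eqref{HMS} without superpotential was settled recently. After work of Gammage--Le \cite{GL}, and simultaneously with Hlavinka's work on acyclic cluster varieties \cite{Hl}, Hu and Shende \cite{HS} proved mirror symmetry for the wrapped Fukaya categories of braid varieties. These include $\cR$, and an embedding $\g\subset SH^1(\cR)$ follows. The wrapped category does not see the compactification $Y$, however, and so it does not single out the finite-dimensional representations. To our knowledge, \eqref{HMS} itself was known only for toric mirrors, that is, for products of projective spaces (see \cite{AKO,Ab}). The case of Grassmannians is recorded as open in \cite{Hl}.

We prove two results.
\begin{enumerate}
\item The equivalence \eqref{HMS} holds for all $G$ and $P$, and for all values of the quantum parameters (Theorem \ref{main}).
\item Let $L\subset\cR$ be the totally positive locus and $L_k$ its $k$-th twist. Every representation of $\g$ on the sections of a nef line bundle on $Y$ is spanned by an explicit subset of $L_k\cap L$, for $k$ large (Theorem \ref{BW}).
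\end{enumerate}
The varieties $\mathbb P^1$, $\mathbb P^1\times\mathbb P^1$ and $\mathbb P^2$ have toric mirrors, so \emph{we assume throughout that $\dim Y\ge3$}.

In Section \ref{prelim} we show that $W$ has no critical points at infinity, so that the right side of \eqref{HMS} is defined. In Sections \ref{tropical} and \ref{branes} we show that $L_k$ meets $L$ in $h^0(Y,kD)$ points, all of degree zero. In Section \ref{ring} we test these points against an exact torus, which turns them into Laurent polynomials. Wall-crossing shows that the polynomials are regular on $\cR^\vee$, and the argument principle bounds their poles along $D$. Counting dimensions then gives the anticanonical ring of $Y$. Sections \ref{equiv} and \ref{action} deduce the theorems.

The theorem of Hu and Shende is an input, used in Lemma \ref{inj}. Several ideas also come from earlier work. The reconstruction of a coordinate ring from twisted sections is due to Abouzaid \cite{Ab}, and the use of arguments of monomials to control discs appears in \cite{Ha}. Real loci as mirrors of the structure sheaf, and automatic generation, are studied in \cite{Pom}. Our degeneration of $\cR$ is the principal coefficient degeneration of \cite{GHKK}. The role of points in Section \ref{equiv} is in the spirit of \cite{Pol}.

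\section{Geometric preliminaries}\label{prelim}

Take $G$ simply connected, with simple roots $\alpha_i$, $i\in I$, and put $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Let $P$ contain the negative Borel subgroup, and let $J\subset I$ index the simple roots of its Levi factor. We may assume that $J$ contains no component of the Dynkin diagram. Put $n=\dim Y$ and $\mu=\operatorname{rk}K_0(Y)$.

Fix a reduced word $(i_1,\dots,i_n)$ for $w=w_Jw_0$, and write $w_l=s_{i_1}\cdots s_{i_l}$. For $i\notin J$, let $l(i)$ be the position $l$ with $w_{l-1}\alpha_{i_l}=\alpha_i$. Coefficients are in $\C$.

\subsection{The mirror}

In the simply connected group with the dual Lie algebra, let $B_-$ be the negative Borel subgroup and $N$ the positive unipotent subgroup. Write $N=N^J\rtimes N_J$, with $N_J$ in the Levi subgroup. Let $x_i(a)$, $x_{-i}(a)$, $h_i(a)$, $\dot s_i$ be the images, in the $i$-th root subgroup, of
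\[
\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\a&1\end{pmatrix},\quad
\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\quad
\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
For $c\in\C^n$ write
\[
x_{i_1}(-c_1)\dot s_{i_1}\cdots x_{i_n}(-c_n)\dot s_{i_n}=u\dot w .
\]
The map $c\mapsto u$ identifies $\C^n$ with $N^J$. Let $p_j(c)$, $j\in I$, be the principal minors of $u\dot w$. Then
\[
\cR=\{c: p_j(c)\ne0\text{ for all }j\}
\]
is the locus where $B_-u\dot w=B_-x$ for a unique $x\in N$. The map $c\mapsto x$ identifies $\cR$ with $N\cap B_-\dot wB_-$, which is an open Richardson variety and hence a braid variety.

Let $\chi_j:N\to\C$ be the simple root characters. Up to sign, $\chi_i(u)=c_{l(i)}$ for $i\notin J$. In these coordinates Rietsch's superpotential is
\[
W_q=\sum_{j\in I}W_j+\sum_{i\notin J}q_iW_{i'},\qquad W_j=\chi_j(x),\quad W_{i'}=c_{l(i)},\quad q_i\in\C^* .
\]
We let $b$ run over the indices $j$ and $i'$, and put $W=\sum_bW_b$. The Jacobian ring of $W_q$ is the quantum cohomology of $Y$ at $q$ \cite{R,Ch}. We need only that its dimension is $\mu$. Gradings are defined by the volume form $\Omega=dc_1\wedge\dots\wedge dc_n/\prod_jp_j$.

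\subsection{Behaviour at infinity}

The pair $(x,u)$ embeds $\cR$ as a closed subvariety of $N\times N$. Let $z_a$ be the exponential coordinates on $N\times N$, and $h_a$ the heights of the corresponding roots. For a common multiple $d$ of the $h_a$, put
\[
s=\max_a|z_a|^{1/h_a},\qquad \|\xi\|=\max_a s^{-h_a}|dz_a(\xi)|,\qquad Q=\sum_a\bigl(|z_a|^{2d/h_a}+|z_a|^2\bigr).
\]
Then $Q$ is a strictly plurisubharmonic exhaustion, and $|d\log Q(\xi)|=O(\|\xi\|)$ for large $s$.

\begin{proposition}\label{tame}
Let $q$ range over a compact semialgebraic set.
\begin{enumerate}
\item There is $C$ such that every point of $\cR$ with $s\ge C$ has a tangent vector $\xi$ with $\|\xi\|\le C$ and $|dW_q(\xi)|\ge s$.
\item For each $T_0$, the critical points of $Q$ on the fibres of $W_q$ over $\{|W_q|\le T_0\}$ lie in a compact set.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde\cR=\{(x,u)\in N\times N:B_-x=B_-u\dot w\}$, an open subset of the flag variety. The group $N_J$ acts on it by $(x,u)\cdot\nu=(x\dot w^{-1}\nu\dot w,u\nu)$, and $\cR$ is a slice. Conjugation by $\dot w^{-1}$ takes the simple roots in $J$ to simple roots. So the projection $\widetilde\cR\to\cR$ is weighted homogeneous, and it suffices to find $\xi$ tangent to $\widetilde\cR$.

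Put $\chi=\sum\chi_j$. The pullback of $W_q$ is $\chi(x)+\chi_q(u)$, where $\chi_q$ is the character with $\chi_q=\sum q_ic_{l(i)}$ on $N^J$ and $\chi_q(\nu)=-\chi(\dot w^{-1}\nu\dot w)$ on $N_J$. Under the Killing form, $\chi$ and $\chi_q$ are given by principal nilpotent elements $F,F_q\in\mathfrak n_-$.

Let $\eta$ be a root vector or a Cartan element, acting on flags from the right. Let $-h$ and $-h'$ be the heights of $\eta$ and $\Ad_{\dot w}\eta$, and put $m=\max(h,h')$. Either $\Ad_{\dot w}\eta$ lies in the Levi subalgebra and $h=h'$, or $h$ and $h'$ have opposite signs. Let $(\bar x,\bar u)$ be obtained from $(x,u)$ by the scaling $z_a\mapsto s^{-h_a}z_a$. The vector $\xi=s^{-m}\eta$ has bounded norm, and
\[
s^{-1}dW_q(\xi)=s^{h-m}\langle\Ad_{\bar x}^{-1}F,\eta\rangle+s^{h'-m}\langle\Ad_{\bar u}^{-1}F_q,\Ad_{\dot w}\eta\rangle .
\]
If (1) fails, these expressions all tend to zero along a sequence with $s\to\infty$. Pass to a limit $(\bar x,\bar u)\ne(1,1)$, with $\bar u\in N^J$.

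The cases $h'>0>h$ show that $\Ad_{\bar u}^{-1}F_q$ has no component in $\mathfrak n^J$. Its Levi component is therefore nilpotent. By Kostant \cite{Ko}, the nilpotent elements of $F_q+\mathfrak b$ form a single free $N$-orbit, and the same holds for the Levi subalgebra. As $N_J$ fixes the part of $F_q$ outside the Levi subalgebra, we get $\bar u\in N_J$. Hence $\bar u=1$. The cases $h\ge0$ now give $\Ad_{\bar x}^{-1}F\in\mathfrak n_-\cap(F+\mathfrak b)=\{F\}$. So $\bar x=1$, a contradiction.

For (2), note that at such a critical point with $s$ large we have $d\log Q=\operatorname{Re}(a\,dW_q)$ for some $a\in\C$, and $a=O(1/s)$ by (1). If (2) fails, the curve selection lemma gives a semialgebraic curve of these points going to infinity. Along it $W_q$ and $q$ are bounded, hence of finite variation. Since $|c_{l(i)}|\le s$, the derivative of $\log Q$ along the curve is $O(|\dot W_q|+|\dot q|)$. So $Q$ stays bounded, which is absurd.
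\end{proof}

\subsection{Fukaya categories}\label{fuk}

Take $T_0$ large, then $C_0$ large, and restrict $W_q$ to $\{|W_q|\le T_0,\ Q\le C_0\}$. By Proposition \ref{tame}, the fibres are transverse to the horizontal boundary. Add to a K\"ahler potential sufficiently convex functions of $|W_q|$ and $Q$ near the boundary, and perturb $W_q$ near its degenerate critical points. In the usual way \cite{S1,Je} this gives an exact Lefschetz fibration with $\mu$ critical points. Its deformation class is independent of the choices and of $q$, so we take $q=1$. The domains above form a smooth pseudoconvex exhaustion, so the completed total space is the Stein manifold $\cR$.

Let $\cC=D^\pi\mathcal F(\cR,W)$ be the split-closed derived Fukaya category of this fibration. Equivalently \cite{GPS}, it is the partially wrapped category stopped at the fibre over $-T_0$. Let $\cW$ be the split-closed derived wrapped category of $\cR$, and $\pi:\cC\to\cW$ the stop removal functor. Compact branes may carry rank one local systems. We use the following standard facts \cite{S1,S3,GPS,Sy}.
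\begin{enumerate}
\item[(F1)] The thimbles of any distinguished basis of vanishing paths form a full exceptional collection in $\cC$.
\item[(F2)] Wrapping once counterclockwise defines an autoequivalence $\sigma$ of $\cC$, with a natural transformation $\sigma\to\mathrm{id}$ that $\pi$ inverts. One has $\Hom_\cW(K,K')=\varinjlim\Hom_\cC(\sigma^kK,K')$. If $K$ or $K'$ is compact, then $\Hom_\cC(K,K')=\Hom_\cW(K,K')$.
\item[(F3)] Let $K$ be the thimble over a path ending along the positive real axis. Push this path slightly counterclockwise and, outside a disc containing the critical values, let it spiral outwards through $k+\frac14$ turns. The thimble $K_k$ over the new path represents $\sigma^kK$, and $\Hom_\cC(\sigma^kK,K)=HF^*(K_k,K)$. The generators over the critical value and the first $j$ crossings span a subcomplex that computes $\Hom_\cC(\sigma^jK,K)$. Its inclusion is the map induced by $\sigma^k\to\sigma^j$.
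\end{enumerate}
These Floer groups, and their products with compact branes, can be computed with the complex structure of $\cR$, using perturbations supported near the Lagrangians.

\begin{lemma}\label{serre}
The Serre functor of $\cC$ takes any thimble $K$ to a shift of $\sigma K$.
\end{lemma}

\begin{proof}
Extend the path of $K$ to a distinguished basis in which it comes last, just before the stop. This gives a full exceptional collection $(K_1,\dots,K_{\mu-1},K)$. Moving the last path across the stop gives the full exceptional collection $(\sigma K,K_1,\dots,K_{\mu-1})$. So $\langle K_1,\dots,K_{\mu-1}\rangle^\perp$ is generated by the exceptional object $\sigma K$. The Serre image of $K$ is an exceptional object of this subcategory.
\end{proof}

\section{Tropical points and sections of line bundles}\label{tropical}

\subsection{The positive chart}

The map $t\mapsto x=x_{i_1}(t_1)\cdots x_{i_n}(t_n)$ is an open embedding $(\C^*)^n\to\cR$ \cite{FZ}. Call $l$ \emph{mutable} if the letter $i_l$ occurs again, and let $l^+$ be its next position. Otherwise call $l$ \emph{frozen}. Define Laurent monomials $y_l$, and $\zeta_l$ for mutable $l$, by
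\begin{equation}\label{y}
t_l^{-1}=y_l\prod_{m>l}y_m^{a_{i_li_m}},\qquad
\zeta_l=\frac{t_l}{t_{l^+}}=\Bigl(y_ly_{l^+}\prod_{l<m<l^+}y_m^{a_{i_li_m}}\Bigr)^{-1}.
\end{equation}

\begin{lemma}\label{chart}
We have $c_l=y_lC_l(\zeta)$, where $C_l$ is a subtraction-free rational function, regular at $0$, with $C_l(0)=1$. On the $\zeta_m$-axis, $C_l=1+\delta_{lm}\zeta_m$. Moreover $p_j=\prod_{i_l=j}y_l$.
\end{lemma}

\begin{proof}
We use the identities
\begin{gather*}
x_i(t)=x_{-i}(1/t)\,h_i(t)\,x_i(-1/t)\,\dot s_i,\qquad x_i(a)h_j(t)=h_j(t)x_i(at^{-a_{ij}}),\\
x_i(a)x_{-i}(a')=x_{-i}\Bigl(\frac{a'}{1+aa'}\Bigr)h_i(1+aa')\,x_i\Bigl(\frac a{1+aa'}\Bigr).
\end{gather*}
Apply the first to the last factor of $x$, which gives $c_n=1/t_n$. Move $x_{-i_n}(1/t_n)h_{i_n}(t_n)$ to the far left, and repeat with the shorter word.

The element $h_{i_n}(t_n)$ rescales all occurrences of a given letter equally. So, by induction, each product $aa'$ that occurs is a nonconstant monomial in $\zeta$ times a subtraction-free function of $\zeta$ equal to $1$ at $0$. Discarding the factors $1+aa'$ gives the recursion \eqref{y}, and this proves the first claim.

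On the $\zeta_m$-axis just one such factor is nontrivial. It is $1+\zeta_m$, and it appears at position $m$ when the letter $m^+$ is removed. It divides the parameter at $m$ by $1+\zeta_m$. Its effect on earlier positions is cancelled when the letter $m$ is removed. This proves the second claim.

Collecting the torus elements shows that $p_j/\prod_{i_l=j}y_l$ is a function of $\zeta$ equal to $1$ at $0$. It is a unit on the chart, hence a monomial, hence $1$.
\end{proof}

The last argument also shows that $\Omega=\pm\bigwedge d\log t_l$. Let $Z_l$ be the monomial obtained from $\zeta_l$ by replacing $y$ with $c$ in \eqref{y}. Then $\zeta\mapsto Z$ is a change of coordinates near $0$ that preserves the coordinate hyperplanes. Since $p_j$ is a polynomial in $c$, we obtain
\begin{equation}\label{P}
p_j=P_j(Z)\prod_{i_l=j}c_l,\qquad P_j(0)=1,\qquad P_j=1-\delta_{j,i_m}Z_m\text{ on the $Z_m$-axis},
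\end{equation}
with $P_j$ a polynomial.

We have $W_j=\sum_{i_l=j}t_l$. The function $W_{i'}$ is a generalized minor of $x$ multiplied by the monomial $p_i$. So, by \cite[Theorem 5.8]{BZ}, every $W_b$ is a Laurent polynomial in $t$ with positive integer coefficients.

Write $t=e^{-(r+\ii\theta)}$, and regard functions on the chart as functions of $r+\ii\theta$. For subtraction-free $f$, put $f^\trop(v)=\lim_{R\to\infty}R^{-1}\log f(Rv)$. Let
\[
\mathfrak F=\{W_b\}\cup\{c_l\}\cup\{p_j^{-1}\}\subset\cO(\cR).
\]
Each $f\in\mathfrak F$ is a monomial $e^{\langle\gamma_f,r+\ii\theta\rangle}$ times a subtraction-free function of $\zeta$ equal to $1$ at $0$. Hence
\begin{equation}\label{cone}
f^\trop(v)=\langle\gamma_f,v\rangle\qquad\text{if $v_l\ge v_{l^+}$ for all mutable $l$.}
\end{equation}
We abbreviate $\gamma_{W_b}$ to $\gamma_b$.

\subsection{The boundary of $G/P$}

Identify the big cell of $Y$ with the unipotent radical $U^J\subset G$. On it consider the generalized minors $\Delta_l=\Delta_{\omega_{i_l},w_l\omega_{i_l}}$. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$. Define monomials $z^v$, $v\in\Z^n$, by
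\[
\Delta_l=z^{d_l},\qquad d_l=\sum_{m\le l,\ i_m=i_l}e_m .
\]
For mutable $l$, the exponent of $\Delta_l$ in $z^v$ is $v_l-v_{l^+}$.

The $\Delta_l$ are distinct irreducible polynomials, and form a seed of the standard cluster structure on $U^J$ \cite{GLS,GY}. The variety $\cR^\vee$ is the locus where the frozen ones are nonzero. The ratio of the two monomials in the $l$-th exchange relation is $z^{\pm n_l}$, where
\[
n_l=e_l+e_{l^+}+\sum_{l<m<l^+}a_{i_mi_l}e_m .
\]
The $n_l$ are linearly independent, and $\cO(\cR^\vee)$ is the upper cluster algebra \cite{GLS,GY}. By \cite[Corollary 1.9]{BFZ} this has the following description.
\begin{quote}
$(*)$ A Laurent polynomial in $z$ lies in $\cO(\cR^\vee)$ if and only if, for each mutable $l$ and each $e>0$, its coefficient of $\Delta_l^{-e}$ is divisible by $(1+z^{n_l})^e$.
\end{quote}

Let $D_j$ be the closure of the zero set of the frozen minor with letter $j$. For $i\notin J$, let $D_{i'}$ be the Schubert divisor of class $\omega_i$ in the complement of the big cell. Then $D=\sum_bD_b$ is the complement of $\cR^\vee$. It is anticanonical \cite[Lemma 5.4]{KLS}, hence ample.

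\begin{lemma}\label{poles}
The order of pole of $z^v$ along $D_b$ is $\langle\gamma_b,v\rangle$.
\end{lemma}

\begin{proof}
For $b=j$, both sides equal $-v_l$, where $l$ is the last occurrence of $j$.

For $b=i'$ it suffices to take $v=d_l$. Put $\omega=\omega_{i_l}$. The function $\Delta_l$ on the unipotent subgroup of $G$ is right invariant under its Levi part. So its order of pole is its degree under right multiplication by the root subgroup of $\alpha_i$. This degree is $\max(0,-\langle w_l\omega,\alpha_i^\vee\rangle)$.

By \eqref{y}, $\langle\gamma_{i'},v\rangle=\tilde v_{l(i)}$, where $v_p=\tilde v_p+\sum_{m>p}a_{i_pi_m}\tilde v_m$. For $v=d_l$ the solution is $\tilde v_p=0$ for $p>l$, and
\[
\tilde v_p=\langle s_{i_{p+1}}\cdots s_{i_l}\omega,\alpha_{i_p}^\vee\rangle=-\langle w_l\omega,w_{p-1}\alpha_{i_p}^\vee\rangle\qquad(p\le l).
\]
Take $p=l(i)$. Since $w_l^{-1}\alpha_i$ is negative exactly when $l\ge l(i)$, the two answers agree.
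\end{proof}

For a divisor $E=\sum m_bD_b$, put
\[
\Pi(E)=\{v\in\Z^n:W_b^\trop(v)\le m_b\text{ for all }b\}.
\]

\begin{lemma}\label{count}
If $E$ is nef, then $\Pi(E)$ has $h^0(Y,E)$ elements.
\end{lemma}

\begin{proof}
For frozen $l$, translation by $d_l$ preserves all $v_m-v_{m^+}$. It therefore adds $\langle\gamma_b,d_l\rangle$ to $W_b^\trop$. By Lemma \ref{poles} we may thus replace $E$ by a linearly equivalent divisor $\sum\lambda_iD_{i'}$. Its space of sections is the irreducible representation $V_\lambda$, where $\lambda=\sum\lambda_i\omega_i$. The conditions indexed by $j\in I$ now say that $v\ge0$.

For $J=\emptyset$, the equality $\#\Pi(E)=\dim V_\lambda$ is the theorem of Berenstein and Kazhdan \cite[Main Theorem 6.15]{BK}; see also \cite{BZ}. For general $J$, extend our word to one for $w_0$ and apply that theorem with $\lambda_j=0$ for $j\in J$. The conditions indexed by $j'$, $j\in J$, involve only the added coordinates. Together with $v\ge0$ they describe the trivial representation of a Levi subgroup, so they force those coordinates to vanish. For such $v$, every factor produced while removing the added letters in the proof of Lemma \ref{chart} has tropicalization zero. So the remaining conditions are those defining $\Pi(E)$.
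\end{proof}

Note that $\Pi(kD)=\{v:W^\trop(v)\le k\}$. Taking $k=0$ shows that $W^\trop(v)>0$ for all $v\neq0$.

\section{Lagrangian branes in the mirror}\label{branes}

Let $L=\{t\in\mathbb R_{>0}^n\}\subset\cR$. The function $\log W$ is proper and strictly convex in $r$. So $L$ is closed, and contains exactly one critical point of $W$, which is nondegenerate. For any K\"ahler potential invariant under complex conjugation, $L$ is the thimble over a real ray. If necessary, we perturb $W$ near the other critical points to move their values off this ray.

\subsection{An exact torus}\label{torus}

Let $\tau=(\tau_l)$ be nonnegative parameters indexed by the mutable positions. Define $p_{j,\tau}$ by replacing each $Z_l$ with $\tau_lZ_l$ in \eqref{P}, and put
\[
\cR_\tau=\{c\in\C^n:p_{j,\tau}\ne0\text{ for all }j\},\qquad\varphi_\tau=\sum_l|c_l|^2+\sum_j|p_{j,\tau}|^{-2}.
\]
This is a smooth family of Stein manifolds. When all $\tau_l$ are positive, rescaling the $c_l$ by positive constants identifies $\cR_\tau$ with $\cR$.

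We have $\cR_0=(\C^*)^n$, and $\varphi_0$ is critical along the unit torus, which is therefore an exact Lagrangian. By Moser's argument it deforms to exact Lagrangian tori $T_\tau\subset\cR_\tau$ for small $\tau$. Fix a small positive $\tau$ and write $T=T_\tau\subset\cR$. This torus lies in the part of the chart where $\zeta$ is small, and is $C^1$-close to an orbit of the compact torus. It follows that:
\begin{itemize}
\item $T$ is graded and meets $L$ transversally in one point;
\item $\theta/2\pi$ identifies $H_1(T)$ with $\Z^n$;
\item each $f\in\mathfrak F$ is nonzero on $T$, and has winding number $\langle\gamma_f,m\rangle$ on the class $m$.
\end{itemize}

\subsection{Twists of the positive locus}

\begin{proposition}\label{twist}
Fix $k\ge0$. There is a Liouville form in the given deformation class, tamed by the complex structure and equal to a multiple of that of $\varphi_\tau$ near $T$, and a thimble $L_k$ representing $\sigma^kL$ as in \textup{(F3)}, with the following properties.
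\begin{enumerate}
\item $L_k$ meets $L$ transversally, in points $a_v$ indexed by $v\in\Pi(kD)$. All have degree zero, and $a_0$ is the critical point.
\item Each $f\in\mathfrak F$ is nonzero on $L_k$. The branch of $\arg f$ on $L_k$ that vanishes at $a_0$ equals $2\pi f^\trop(v)$ at $a_v$.
\item Near $T$, the Lagrangian $L_k$ is $C^1$-close to $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The potential.} Since $\cR$ is open in $\C^n$, the complement of the chart is the zero set of a regular function, necessarily a monomial in $t$. Hence there are monomials $M_1,\dots,M_n\in\cO(\cR)$ with independent exponents. Choose $p$ so that $(W^pM_l)^\trop$ is positive away from $0$ for all $l$. Put
\[
\varphi=\sum_l\psi(\log|W^pM_l|)+\delta\varphi_\tau .
\]
Here $\psi$ is convex, vanishes on a half-line long enough that the first term is zero near $T$, and has $\psi''=1$ for large arguments. Wherever all $|W^pM_l|$ are large, the first term restricts on the fibres of $W$ to the flat form $\sum d\log|M_l|\wedge d\arg M_l$. We work with this flat form at first. Let $|r|$ be the associated Euclidean norm.

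\emph{The vanishing cycles.} Let $f$ be a Laurent polynomial with positive coefficients. For small $\epsilon$,
\begin{equation}\label{est}
\log f((1+\ii\epsilon)r)=(1+\ii\epsilon)\log f(r)+O(\epsilon),
\end{equation}
uniformly in $r$ and with all derivatives. To see this, factor out the largest term at $r$ and use $e^{s}|e^{\ii\epsilon s}-1|\le\epsilon|s|e^s$, which is $O(\epsilon)$ for $s$ bounded above. For the same reason, $\log f$ has bounded derivatives on a neighbourhood of fixed size of the plane $\{\theta=\epsilon r\}$. These statements pass to quotients, so they apply to all of $\mathfrak F$.

Let $R$ be large. For $\rho\in[R,R+1]$ and $\alpha\in[0,2\pi k+\pi/2]$, put $\epsilon=\alpha/(\rho+1)$. The plane $\{\theta=\epsilon r\}$ is Lagrangian for the flat form. By convexity, $|d\log W|$ is bounded below on $\{\log W(r)=\rho\}$. So, by \eqref{est}, the plane meets the hypersurface $\{\log|W|=\rho\}$ in a sphere, on which $\arg W=\alpha+O(\epsilon)$. Project this sphere along the characteristics of the hypersurface into the fibre over $e^{\rho+\ii\alpha}$. The displacement is $O(\epsilon)$ with all derivatives, so the image is an embedded Lagrangian sphere $V(\rho,\alpha)$ in the fibre. It lies where the $|W^pM_l|$ are large. On it,
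\begin{equation}\label{args}
\theta=\epsilon r+O(\epsilon),\qquad\arg f=\epsilon f^\trop(r)+O(\epsilon)\quad(f\in\mathfrak F).
\end{equation}
The sphere $V(\rho,0)$ is the intersection of $L$ with the fibre.

\emph{Intersections in a fibre.} Take $\alpha=2\pi j$, with $1\le j\le k$. A point of $V(\rho,\alpha)\cap L$ has $\theta=2\pi v$ for some $v\in\Z^n$. By \eqref{args}, it lies within bounded distance of $r_v=(\rho+1)v/j$. For large $R$ this forces $W^\trop(v)=j$.

Fix such a $v$ and move the origin to $r_v+2\pi\ii v$. The plane again has equation $\theta=\epsilon r$. As $R\to\infty$, the function $e^{-\rho-1}W$ converges on compact sets to $W_v$, the sum of the terms of $W$ whose exponents pair to $j$ with $v$. The plane is the time $\epsilon$ image of $L$ under the Hamiltonian $|r|^2/2$. Hence, on any fixed ball, $V(\rho,\alpha)$ is the graph over $V(\rho,0)$ of $\epsilon\,d(|r|^2/2)+O(\epsilon^2)$. Also, $V(\rho,0)$ converges to the convex hypersurface $\{\log W_v(r)=-1\}$.

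At a critical point of $|r|^2$ on this hypersurface, $r=-\kappa\nabla\log W_v$ for some $\kappa$. The coefficients of $W_v$ are at least $1$, so
\[
\langle\nabla\log W_v,r\rangle\le\log W_v(r)=-1 .
\]
Thus $\kappa>0$, and the critical point is the point of $\{\log W_v\le-1\}$ nearest to the origin. It exists and is unique, and the Hessian $\mathrm{Id}+\kappa\operatorname{Hess}\log W_v$ is positive definite. So, for large $R$, each $v$ contributes exactly one intersection point. There the tangent space of $V(\rho,\alpha)$ is obtained from that of $V(\rho,0)$ by small positive rotations.

Now fix $R$, and take $\delta$ small. By Moser's argument the spheres can be perturbed to be Lagrangian for $\varphi$, keeping $V(\rho,0)$ fixed. The conclusions above persist.

\emph{The thimble.} Choose the path in (F3) so that its spiral part is $e^{\rho+\ii\alpha}$, with $\alpha$ increasing as $\rho$ goes from $R$ to $R+1$. After an arbitrarily small change, the family of spheres along the spiral starts at the vanishing cycle, and is parallel near the ends and near the crossings with the real axis.

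The spheres are simply connected, as $n\ge3$. So the family differs from parallel transport by a Hamiltonian isotopy in the fibres. Add to the Liouville form a term $H\,ds$, where $s$ is the path parameter, so that the family becomes parallel. The function $H$ is supported over a thin strip around the spiral, away from the real axis. Add also to $\varphi$ a large multiple of a subharmonic function of $|W|$ that vanishes near $T$ and is strictly subharmonic over the strip. This leaves parallel transport unchanged, and makes the complex structure tame the resulting forms as $H$ is turned on. Finally choose $T_0$ and $C_0$ so that the whole construction lies in the interior.

The thimble $L_k$ is now close to $L$ over the initial part of the path, and is the union of our spheres over the spiral. This gives (3), and \eqref{args} gives (2). It also gives the list of intersection points in (1).

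It remains to find their degrees. The point $a_0$ represents the identity. By \eqref{est}, the phase of $\Omega/d\log W$ is close to zero on all the spheres. So, along the spiral, the phase of $L_k$ is close to the angle of the path in the $\log W$-plane, which lies between $0$ and $\pi/2$. At $a_v$ the tangent space of $L_k$ is obtained from that of $L$ by rotations through $n$ angles in $(0,\pi/2)$, of which $n-1$ are vertical and one is horizontal. The phase is the sum of these angles, so the degree is zero.
\end{proof}

Put $A=\Hom^*_\cW(L,L)$. Facts (F2) and (F3) give the following.

\begin{corollary}\label{filt}
The algebra $A$ is concentrated in degree zero. The map $\Hom^*_\cC(\sigma^kL,L)\to A$ is injective for $k\ge0$. Its image $A_k$ has basis $\{a_v:v\in\Pi(kD)\}$, and $a_0=\pm1$.
\end{corollary}

\section{Closed-open maps and the homogeneous coordinate ring}\label{ring}

Let $T'$ be an exact graded torus in $\cR$, and $\varrho$ a rank one local system on it. The closed-open map $SH^0(\cR)\to HF^0(T'_\varrho,T'_\varrho)=\C$ depends on $\varrho$ as a Laurent polynomial. It thus defines a ring map
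\[
\ell_{T'}:SH^0(\cR)\to\C[H_1(T')].
\]
This map is invariant under deformations of the Liouville form and of the exact torus. The ring $SH^0$ acts centrally on Floer cohomology. So, for two such tori,
\begin{equation}\label{central}
HF^*(T'_\varrho,T''_{\varrho'})\ne0\quad\Longrightarrow\quad\ell_{T'}(a)(\varrho)=\ell_{T''}(a)(\varrho')\text{ for all }a .
\end{equation}
We write $\ell=\ell_T$, with values in $\C[\Z^n]=\C[z^{\pm1}]$.

Hu and Shende \cite{HS} prove that the wrapped Fukaya category of a braid variety, with its affine K\"ahler structure, is the derived category of coherent sheaves on the Langlands dual braid variety. We use only the consequence that
\begin{equation}\label{HS}
\cW\simeq D^b\Coh(X)\quad\text{for some smooth connected affine variety $X$ of dimension $n$.}
\end{equation}
The grading in \eqref{HS} must be ours. Any other differs from it by a nonzero class $\beta\in H^1(\cR;\Z)$. It would put $a_v$ in degree $\pm\langle\beta,v\rangle$, and make $\Hom^*_\cW(L,L)$ unbounded.

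\begin{lemma}\label{inj}
The object $L$ split-generates $\cW$. The closed-open map $SH^0(\cR)\to A$ is an isomorphism, and $\ell:A\to\C[z^{\pm1}]$ is injective.
\end{lemma}

\begin{proof}
Under \eqref{HS}, $L$ is a nonzero perfect complex with no self-extensions of nonzero degree. At each point of $X$, a minimal free model must be concentrated in one degree. Otherwise Nakayama's lemma gives a nonzero class in the top degree of its endomorphism complex. So $L$ is a shifted vector bundle, and it split-generates. Its endomorphism algebra has the one-dimensional module $\Hom(L,T_\varrho)$, so the rank is one. Hence $A=\cO(X)=HH^0(\cW)$, and this is $SH^0(\cR)$ by \cite{Ga}.

The algebra $A$ acts on $\Hom(L,T_\varrho)$ by the character $a\mapsto\ell(a)(\varrho)$. The objects $T_\varrho$ are pairwise non-isomorphic and $L$ generates, so these characters are distinct. Thus $\ell$ defines an injective morphism $(\C^*)^n\to X$. Since $X$ is irreducible of dimension $n$, this morphism is dominant.
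\end{proof}

\begin{proposition}\label{newton}
If $z^m$ occurs in $\ell(a_v)$, then $\langle\gamma_f,m\rangle\le f^\trop(v)$ for all $f\in\mathfrak F$. In particular, $z^{d_l}\in\ell(A)$ for every $l$.
\end{proposition}

\begin{proof}
Consider the product
\[
CF(L,T_\varrho)\otimes CF(L_k,L)\to CF(L_k,T_\varrho).
\]
Both complexes involving $T$ have rank one. So multiplication by $a_v$ is given by a Laurent polynomial $\tilde\ell(a_v)$. The boundary of a contributing triangle runs along $L_k$ from $T$ to $a_v$, returns along $L$, and then follows a path in $T$. This path is closed up by a short segment. We fix the convention for holonomy so that the triangle contributes $z^m$ if this loop has class $-m$.

The function $f$ is positive on $L$. By Proposition \ref{twist} and Section \ref{torus}, its winding number around the boundary is $f^\trop(v)-\langle\gamma_f,m\rangle$. The triangle is holomorphic near $\{f=0\}$, so this number is nonnegative. This proves the inequalities for $\tilde\ell$.

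Suppose that $v$ lies in the cone of \eqref{cone}. Then $\langle\gamma_f,m-v\rangle\le0$ for all $f$. The $\gamma_{c_l}$ form a basis, and $\sum_l\gamma_{c_l}+\sum_j\gamma_{1/p_j}=0$. So $m=v$. In particular $\tilde\ell(a_0)$ is a constant, and it is nonzero because $a_0$ is an isomorphism in $\cW$. Hence $\ell(a_v)=\pm\tilde\ell(a_v)/\tilde\ell(a_0)$ satisfies the same inequalities.

Finally, $d_l$ lies in the cone. So $\ell(a_{d_l})$ is a multiple of $z^{d_l}$, and it is nonzero by Lemma \ref{inj}.
\end{proof}

We recall Seidel's local wall-crossing formula (\cite[Proposition 11.8]{S2}, \cite[Lemma 4.16]{PT}). The surface $\{(a,b)\in\C^2:ab\neq1\}$ contains exact tori of Clifford and Chekanov type. Each is a union of orbits of the action $(e^{\ii\theta}a,e^{-\ii\theta}b)$ over a loop in the $ab$-plane, and the Clifford loop encloses both $0$ and $1$. In suitable bases of first homology, each consisting of the orbit and a lift of the loop, local systems with holonomies $(X_1,X_2)$ and $(X_1,X_2(1\pm X_1)^{\pm1})$ have nonzero Floer cohomology. The signs depend on conventions, and will not matter.

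\begin{proposition}\label{wall}
After rescaling the coordinates $z$ by constants, $\ell(A)\subset\cO(\cR^\vee)$.
\end{proposition}

\begin{proof}
Fix a mutable $l$. Let $\tau^0$ have a small positive entry $\tau_l$, and all other entries zero. By \eqref{P},
\[
\cR_{\tau^0}=\{ab\ne\tau_l\}\times(\C^*)^{n-2},\qquad a=c_l,\quad b=c_{l^+}\prod_{l<m<l^+}c_m^{a_{i_li_m}},
\]
where the remaining $c_m$ are the coordinates on the second factor. Interpolate linearly between $\varphi_{\tau^0}$ and the product potential
\[
|a|^2+|b|^2+|ab-\tau_l|^{-2}+\sum_{m\ne l,l^+}(|c_m|^2+|c_m|^{-2}).
\]
At $\tau_l=0$ all of these potentials are critical along the unit torus. So, for small $\tau_l$, the exact torus persists throughout the interpolation. This identifies $T_{\tau^0}$ with the product of a Clifford torus and the unit torus.

Let $T'$ correspond to the product of a Chekanov torus and the unit torus. Using the Liouville flow, place $T'$ in a sublevel set of $\varphi_{\tau^0}$ that contains all the critical points. For positive $\tau$ close to $\tau^0$, Moser's argument embeds this Liouville domain exactly in $\cR_\tau\cong\cR$, taking $T_{\tau^0}$ to $T_\tau$. Floer cohomology of compact exact Lagrangians is unchanged by such an embedding. Moreover $\ell$ does not depend on the small positive parameter $\tau$. So we may apply \eqref{central} to $T$ and $T'$.

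The orbit class has $y$-coordinates $e_l-e_{l^+}$. By \eqref{y}, it is $\pm n_l$ in $H_1(T)=\Z^n$. Since $ab=Z_l^{-1}$, the winding number of $ab$ on the class $v$ is $\pm(v_l-v_{l^+})$, which up to sign is the exponent of $\Delta_l$. For $a\in A$, write $\ell(a)=\sum_e\ell_e$, where $\ell_e$ has degree $e$ in $\Delta_l$. The wall-crossing formula and the K\"unneth theorem give signs $\kappa_l,\varepsilon$, independent of $a$, such that
\[
\sum_e(1+\kappa_lz^{n_l})^{\varepsilon e}\,\ell_e
\]
is a Laurent polynomial. Indeed, it is $\ell_{T'}(a)$ up to a monomial change of variables.

By Proposition \ref{newton}, this applies to the monomial $\Delta_l$. Hence $\varepsilon=1$, and $\ell_{-e}$ is divisible by $(1+\kappa_lz^{n_l})^e$ for all $e>0$. The $n_l$ are independent, so one rescaling makes all $\kappa_l=1$. Now apply $(*)$.
\end{proof}

\begin{theorem}\label{coord}
Let $E=\sum m_bD_b$ be nef, with all $m_b\le k$. Then $\{\ell(a_v):v\in\Pi(E)\}$ is a basis of $H^0(Y,E)\subset\cO(\cR^\vee)$. In particular, $\ell$ identifies $A_k$ with $H^0(Y,kD)$, and $A$ with $\cO(\cR^\vee)$.
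\end{theorem}

\begin{proof}
By Proposition \ref{wall}, $\ell(a_v)$ is regular on $\cR^\vee$. By Proposition \ref{newton} and Lemma \ref{poles}, each of its monomials has a pole of order at most $W_b^\trop(v)$ along $D_b$. So $\ell(a_v)\in H^0(Y,E)$ for $v\in\Pi(E)$. These elements are independent by Corollary \ref{filt} and Lemma \ref{inj}. By Lemma \ref{count}, there are $h^0(Y,E)$ of them.
\end{proof}

\section{The equivalence of categories}\label{equiv}

From now on, $L_k$ denotes $\sigma^kL$ for any $k\in\Z$. Let $S=\bigoplus_{k\ge0}H^0(Y,kD)$. In $\cW$, identify all the $L_k$ with $L$ by the natural transformation in (F2). By naturality and Theorem \ref{coord}, $\pi$ identifies $\Hom^*_\cC(L_k,L_j)$ with $S_{k-j}$ for $k\ge j$. These identifications respect composition.

Consider the directed $A_\infty$-subcategory of $\cC$ with objects $L_k$, in which only the morphisms $L_k\to L_j$ with $k\ge j$ are kept. Its cohomology lies in degree zero, so it is formal. Its modules are therefore complexes of graded $S$-modules. Restricting Yoneda modules and sheafifying gives an exact functor
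\[
\Theta:\cC\to D\operatorname{QCoh}(Y),\qquad K\mapsto\Bigl(\bigoplus_k\hom_\cC(L_k,K)\Bigr)^{\sim}.
\]
We have $\Theta L_j=\cO(-jD)$. For a local system $\varrho$, regarded as a point of the torus in $\cR^\vee$, we have $\Theta T_\varrho=\cO_\varrho$.

Restriction to $\cR^\vee$ inverts the section defining $D$. So, by (F2),
\begin{equation}\label{restr}
\Theta K|_{\cR^\vee}\cong\hom_\cW(L,\pi K)
\end{equation}
as $A$-modules, functorially in $K$.

\begin{proposition}\label{ff}
The map $\Theta:\Hom^*_\cC(L_k,L_j)\to\Ext^*_Y(\cO(-kD),\cO(-jD))$ is an isomorphism for all $k,j$.
\end{proposition}

\begin{proof}
For $k\ge j$, the target is concentrated in degree zero by Kodaira vanishing, and the map is the identity of $S_{k-j}$.

Let $k<j$. The target is concentrated in degree $n$, and is dual to $S_{j-k-1}$. By Lemma \ref{serre}, the source has the same total dimension. So it suffices to prove surjectivity.

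By construction, $\Theta$ is an isomorphism on $\Hom^*(L_k,T_\varrho)$. It is also an isomorphism on $\Hom^*(T_\varrho,L_j)$. Indeed, this group is unchanged by $\pi$, the functor $\hom_\cW(L,-)$ is fully faithful by Lemma \ref{inj}, and \eqref{restr} applies because $\cO_\varrho$ is supported in $\cR^\vee$. So the image of $\Theta$ contains every composite
\[
\cO(-kD)\to\cO_\varrho\to\cO(-jD)[n].
\]
Under Serre duality, these are the evaluation functionals on $S_{j-k-1}$ at points of a dense torus. They span the dual space.
\end{proof}

Let $\mathcal D\subset\cC$ be the thick subcategory generated by the $L_k$. The powers of an ample line bundle split-generate $D^b\Coh(Y)$ \cite{Or}. So $\Theta$ restricts to an equivalence $\mathcal D\simeq D^b\Coh(Y)$.

It remains to see that $\mathcal D=\cC$. The category $\mathcal D$ is saturated and $\cC$ is proper, so $\mathcal D$ is admissible. By Lemma \ref{serre}, the Serre functor preserves $\mathcal D$. Hence the left and right orthogonals of $\mathcal D$ agree, and $\cC=\mathcal D\oplus\mathcal D^\perp$.

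By (F1), $\cC$ has a full exceptional collection of length $\mu$. Each member is indecomposable, so it lies in one of the two summands. The members lying in $\mathcal D$ give a basis of $K_0(\mathcal D)=K_0(Y)$, which has rank $\mu$. So all of them lie in $\mathcal D$. Since the fibration is independent of $q$ up to deformation, we have proved the following.

\begin{theorem}\label{main}
For every $G$, $P$ and $q$, there is an equivalence
\[
D^\pi\mathcal F(\cR,W_q)\simeq D^b\Coh(G/P).
\]
For $q=1$ it takes $\sigma^kL$ to the $k$-th power of the canonical bundle, and it takes stop removal to restriction to $\cR^\vee$.
\end{theorem}

In particular, the thimbles give a full exceptional collection on $G/P$. The existence of such collections was first proved by Samokhin and van der Kallen \cite{SvdK}, by different methods.

\section{Action on Lagrangian branes}\label{action}

The closed-open map $SH^*(\cR)\to HH^*(\cW)$ is an isomorphism \cite{Ga}, and it respects the bracket. By Lemma \ref{inj} and Theorem \ref{coord}, it identifies $SH^1(\cR)$ with the Lie algebra of derivations of $A=\cO(\cR^\vee)$. The action of $G$ on $Y$ therefore gives an embedding $\g\subset SH^1(\cR)$.

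Since $HW^1(L,L)=0$, the Lagrangian $L$ is $\g$-invariant in the sense of \cite{LP}. Equip two copies of $L$ with the cochains that appear in that definition, and let $\gamma:\g\to A$ be their difference. As $A$ is commutative, the map constructed in \cite[Sections 3 and 6]{LP} from the closed-open operation $\Phi^1_1$ is
\[
\rho(\xi)(a)=\xi(a)+\gamma(\xi)\,a .
\]
It is a representation exactly when $\gamma$ is a Lie algebra cocycle.

Let $E=\sum m_bD_b$, and let $s_E$ be the canonical rational section of the $G$-equivariant line bundle $\cO(E)$. It is a trivialization over $\cR^\vee$. Take the cocycle $\gamma(\xi)=(\xi\cdot s_E)/s_E$, and call the resulting representation $\rho_E$. Then $a\mapsto\ell(a)s_E$ intertwines $\rho_E$ with the action of $\g$ on $H^0(\cR^\vee,\cO(E))$. Theorem \ref{coord} and the classical Borel--Weil theorem now give our second result.

\begin{theorem}\label{BW}
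Let $E=\sum m_bD_b$ have class a dominant weight $\lambda$, and let $k\ge\max_b m_b$. The span of the intersection points
\[
\{a_v:v\in\Pi(E)\}\subset L_k\cap L
\]
in $HW^0(L,L)$ is stable under $\rho_E$. It is the irreducible representation of $\g$ of highest weight $\lambda$.
\end{theorem}

For $E=kD$, the span is that of all the points of $L_k\cap L$. Taking $P$ to be a Borel subgroup, we obtain every finite-dimensional irreducible representation of $\g$, each with a basis of intersection points. We do not address whether this basis agrees with the theta basis of \cite{GHKK}, or with one of the canonical bases of representation theory.

\end{document}
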